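\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{MainTheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[equation]{Definition}
\newtheorem{Question}[equation]{Question}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cR}{\mathcal R}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\De}{\Delta}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\add}{\operatorname{add}}
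\newcommand{\rk}{\operatorname{rank}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\St}{\mathrm{St}}

\begin{document}

\title[Tilting complexes in non-abelian defect]{{\bf Deligne--Lusztig tilting complexes for blocks with non-abelian defect groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite reductive group and an integer $d$, we form the sum of the Deligne--Lusztig inductions of Gelfand--Graev modules from all $d$-split Levi subgroups, and prove that this complex has no self-extensions in non-zero degrees. When $d$ is the order of $q$ modulo an odd good prime $\ell$, we prove that it is a tilting complex for the $\ell$-block of the Steinberg character, with no assumption on the defect groups. The principal block is thus derived equivalent to an analogue of a generalized Schur algebra for the relative Weyl group. The equivalence turns Lusztig induction and restriction for $d$-split Levi subgroups into exact functors.
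\end{abstract}

\maketitle

\section{Introduction}

This paper constructs derived equivalences for blocks of finite reductive groups whose defect groups need not be abelian. For abelian defect groups, Brou\'e \cite{Br1} predicted that the cohomology of a single Deligne--Lusztig variety is a tilting complex. In general it is too small. We show that a tilting complex reappears when the single variety is replaced by a family of varieties, one for each parabolic subgroup of the relative Weyl group. This parallels the passage from the group algebra of a symmetric group to a Schur algebra.

To be more precise, let $G$ be a connected reductive group with connected centre, and let $F$ be a Frobenius endomorphism for an $\mathbb F_q$-structure. Let $\ell\nmid q$ be a prime and $\cO$ a large enough complete discrete valuation ring with residue field $k=\bar{\mathbb F}_\ell$. Fix $d\geq1$. To a $d$-split Levi subgroup $L$ we attach a Deligne--Lusztig variety $Y_L$, chosen as in \S\ref{SSAdm}, and the summand $\Gamma_L$ of the Gelfand--Graev module of $L^F$ which lies in the unipotent blocks. Set
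$$
\cT_L:=R\Gamma_c(Y_L,\cO)[\dim Y_L]\otimes_{\cO L^F}\Gamma_L,\qquad
\cT(G):=\bigoplus_L\cT_L,\qquad \cS_d(G):=\End(\cT(G))^{\rm op}.
$$
For most of our results we assume:
\begin{equation}\label{EA}
\begin{split}
&\text{$\ell$ is odd and good for $G$, $\ell\neq3$ if $G^F$ has a factor of type ${}^3D_4$,}\\
&\text{and $d$ is the order of $q$ modulo $\ell$.}
\end{split}
\end{equation}
Let $\cB(G)$ be the block of $\cO G^F$ containing the Steinberg character. Let $L_0$ be the centralizer of a Sylow $\Phi_d$-torus and $W_d=N_{G^F}(L_0)/L_0^F$ the relative Weyl group. Under (\ref{EA}), $\cB(G)$ is the principal block if $L_0$ is a torus. It is always derived equivalent to the principal block, by Alvis--Curtis duality \cite{CRi}.

Our first result is that $\cT(G)$ is a tilting complex for $\cB(G)$. The case of interest is $\ell\mid|W_d|$, where the Sylow $\ell$-subgroups are non-abelian. Here the larger Levi subgroups cannot be omitted. For instance, if $G=GL_\ell$ and $d=1$, then $\cT_{L_0}$ is a projective module which misses the cuspidal simple module of the principal block. Our second result computes the size of $\cS_d(G)$ from $\ell$-local data. Our third result shows that, on the side of the algebras $\cS_d$, Lusztig induction and restriction are exact, as Harish-Chandra induction and restriction are on the side of the groups.

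The motivation comes from symmetric groups. By \cite{CR,EK}, and as conjectured by Turner \cite{T}, their blocks of arbitrary defect are derived equivalent to generalized Schur algebras. These algebras take over the role of the wreath products in Brou\'e's conjecture. Kleshchev and Muth \cite{KM} developed their general theory, and expressed the expectation that algebras of this kind govern blocks of other groups as well. The algebras $\cS_d(G)$ provide such a model uniformly in all Lie types. In \S\ref{SSGL} we compare them with the algebras $S^A(n,d)$ of \cite{KM}.

The varieties $Y_L$ are those of Brou\'e--Michel \cite{BMi} and Digne--Michel \cite{DM2}. Their description by rotating an eigenvector goes back to these papers and to He--Nie \cite{HN}. The literature known to us concerns mainly the summand $\cT_{L_0}$. Its tilting property was established in cases of cyclic defect, see \cite{DR} and the references there. Disjointness of its cohomology groups in characteristic zero was proved for regular elements in split type $A$ in \cite{BDR}, and is the subject of the recent preprint \cite{E4}. We do not use that statement and claim no novelty for it. Morphisms between $\cT_G=\Gamma_G$ and the complexes attached to tori were computed by Dudas \cite{D}. Our main tool is the description of the representations of $G^F$ as the trace of Frobenius on the Hecke category, due to Eteve \cite{E1,E2,E3}, Zhu \cite{Z} and Gaitsgory--Rozenblyum--Varshavsky \cite{GRV}.

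The paper is organized as follows. In Section~\ref{SDL} we define the complexes $\cT_L$, and in Section~\ref{SHecke} we translate their extensions into the Hecke category. Section~\ref{SRot} contains the key computation. We rotate two eigenvectors $a,b$ at the same speed, and show that every correction term produced by crossing a wall increases the symplectic pairing $\im\langle a,vb\rangle$, $v\in W$. Section~\ref{SGen} deals with generation. Together they give the first main theorem, which appears as Theorems~\ref{TVan} and~\ref{TTilt}.

\begin{MainTheorem}\label{T1}
For all $\ell\nmid q$ and all $d$, we have $\Hom(\cT(G),\cT(G)[n])=0$ for $n\neq0$, and $\cS_d(G)$ is $\cO$-free. Under {\rm(\ref{EA})}, $\cT(G)$ is a tilting complex for $\cB(G)$. In particular, the principal block of $\cO G^F$ is derived equivalent to $\cS_d(G)$.
\end{MainTheorem}

In Section~\ref{SAlg} we study $\cS_d(G)$. For a $d$-split $L\supseteq L_0$ let $W_d(L)=N_{L^F}(L_0)/L_0^F$, and let $\gamma(L)$ be the number of conjugacy classes of $\ell$-elements in the finite dual group of $L^F$. The next result is Theorem~\ref{TRank}.

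\begin{MainTheorem}\label{T2}
For $d$-split Levi subgroups $L,M\supseteq L_0$ we have
$$
\rk\Hom(\cT_L,\cT_M)=\sum_{x\in W_d(L)\backslash W_d/W_d(M)}\gamma(L\cap{}^xM).
$$
Under {\rm(\ref{EA})}, the algebra $\cS_d(G)$ has $|\Irr W_d|$ simple modules.
\end{MainTheorem}

The third main theorem is Theorem~\ref{TExact}.

\begin{MainTheorem}\label{T3}
Assume {\rm(\ref{EA})} and let $L$ be a $d$-split Levi subgroup. Under the equivalences of Theorem~\ref{T1}, the induction and restriction functors between $D^b(\cB(L))$ and $D^b(\cB(G))$ defined by $R\Gamma_c(Y_L,\cO)[\dim Y_L]$ are exact for the standard $t$-structures of $\cS_d(L)$ and $\cS_d(G)$.
\end{MainTheorem}

We do not give a presentation of $\cS_d(G)$. In particular, for abelian defect groups we do not identify it with the Brauer correspondent, so Brou\'e's conjecture itself is not claimed. Generation is not treated at bad primes or for the other unipotent blocks, apart from the remark on $GL_n$ in \S\ref{SSGL}.

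\section{Deligne--Lusztig complexes}\label{SDL}

Throughout the paper $G,F,\ell,\cO,k$ and $d$ are as in the introduction. We assume (\ref{EA}) only where this is stated. Levi subgroups of $G$ again have connected centre.

\subsection{Induction functors}
Fix an $F$-stable maximal torus $T$ and an $F$-stable Borel subgroup $TU$. Let $W$ be the Weyl group, with length function $l$, and let $\Phi\supset\Pi$ be the roots and the simple roots. Let $V$ be the real span of $\Phi$ and $\phi$ the automorphism of $V$ of finite order induced by $F$. It permutes $\Pi$, and $F$ acts on $W$ by $\phi(w):=\phi w\phi^{-1}$. For $J\subseteq\Pi$ we have $\Phi_J$, $W_J$, the longest element $w_J$, and the standard parabolic subgroup $P_J=L_JU_J$.

By a {\em pair} we mean $(J,w)$ with $J\subseteq\Pi$, $w\in W$ and $w\phi(J)=J$. Then $w$ is the shortest element of $W_Jw$. The group $L_J$ with the Frobenius $\dot wF$ is identified, by Lang's theorem, with an $F$-stable Levi subgroup $L$ of $G$. The variety
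$$
Y_{J,w}:=\{gU_J\in G/U_J\mid g^{-1}F(g)\in U_J\dot wF(U_J)\}
$$
has dimension $l(w)$ and carries commuting actions of $G^F$ and $L^F$. Its cohomology is represented by a bounded complex of bimodules which are projective on both sides \cite{Ri3}. Set
$$
R_{J,w}:=R\Gamma_c(Y_{J,w},\cO)[l(w)]\otimes_{\cO L^F}-.
$$
The dual complex defines a functor ${}^*R_{J,w}$ which is both left and right adjoint to $R_{J,w}$. If $(J',w')$ is a pair for $L$, then $(J',w'w)$ is a pair for $G$, and by transitivity \cite{BoR},
\begin{equation}\label{ETrans}
R_{J,w}\circ R^L_{J',w'}\cong R_{J',w'w}.
\end{equation}

Let $e_G$ be the sum of the unipotent block idempotents of $\cO G^F$, and let $\Gamma_G$ be the $e_G$-part of the Gelfand--Graev module. It is projective, and its only unipotent constituent is $\St_G$. For a pair $(J,w)$ with Levi subgroup $L$ we have the perfect complex
$$
\cT_{J,w}:=R_{J,w}(\Gamma_L).
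$$
For $y\in W$ let $\cR_y$ be the sum of the Deligne--Lusztig characters $R_{T_y}^G(\xi)$ over all $\xi\in\Irr T^{yF}$ of $\ell$-power order. By \cite[6.8, 10.7]{DL} and transitivity,
\begin{align}
\langle\cR_y,\cR_{y'}\rangle&=|T^{yF}|_\ell\cdot\sharp\{v\in W\mid y\phi=vy'\phi v^{-1}\},\label{EOrth}\\
[\cT_{J,w}]&=\frac1{|W_J|}\sum_{y\in W_Jw}(-1)^{l(y)}\cR_y.\label{EChar}
\end{align}
The case $J=\Pi$ of (\ref{EChar}) is the character of $\Gamma_G$.

\subsection{Admissible pairs}\label{SSAdm}
Set $\theta:=2\pi/d$ if $d\geq2$, and $\theta:=0$ if $d=1$. Thus $0\le\theta\leq\pi$, and $\zeta:=e^{i\theta}$ is a primitive $d$th root of unity. Extend a $W\langle\phi\rangle$-invariant inner product on $V$ to a Hermitian form $\langle\cdot,\cdot\rangle$ on $V_\C$, linear in the first argument. For $\alpha\in\Phi$ write $\alpha(z):=\langle z,\alpha\rangle$.

We say that $z\in V_\C$ is {\em dominant of type $J$} if $\alpha(z)=0$ for $\alpha\in J$ and $\re\alpha(z)>0$ for $\alpha\in\Pi\setminus J$. The stabilizer of $z$ in $W$ is then $W_J$.

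\begin{Definition}
A pair $(J,w)$ is {\em admissible} if there is $a\in V_\C$, dominant of type $J$, with $w\phi a=\zeta a$. We say that $a$ is a {\em vector for} $(J,w)$.
\end{Definition}

If $a$ is dominant of type $J$ and is a $\zeta$-eigenvector of some $y\phi\in W\phi$, then $y\phi$ normalizes $W_J$. So $a$ is a vector for $(J,w)$, where $w$ is the shortest element of $W_Jy$.

The Levi subgroups of admissible pairs are exactly the $d$-split Levi subgroups, up to $G^F$-conjugacy. Indeed, the latter correspond to the cosets $W_ay\phi$, where $W_a$ is the stabilizer of a vector $a$ with $y\phi a=\zeta a$ \cite{BM,DM2}. After multiplying $a$ by a generic scalar and moving it by $W$, it is dominant of some type. We now define
$$
\cT(G):=\bigoplus_{(J,w)\ \rm admissible}\cT_{J,w}.
$$
In the introduction, $Y_L$ and $\cT_L$ stand for $Y_{J,w}$ and $\cT_{J,w}$, with $(J,w)$ any admissible pair whose Levi subgroup is $L$. Corollary~\ref{CInd} shows that under (\ref{EA}) the choice does not matter.

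\begin{Lemma}\label{LTrans}
Let $(J,w)$ be admissible, with Levi subgroup $L$. Then $R_{J,w}\cT(L)$ is a direct summand of $\cT(G)$.
\end{Lemma}
\begin{proof}
Let $a$ be a vector for $(J,w)$, and let $a'$, in the complex span of $J$, be a vector for an admissible pair $(J',w')$ of $L$. For small $\epsilon>0$, the vector $a+\epsilon a'$ is dominant of type $J'$. Since $w'$ fixes $a$, it is a $\zeta$-eigenvector of $w'w\phi$. So $(J',w'w)$ is admissible, and we apply (\ref{ETrans}).
\end{proof}

\section{The Hecke category}\label{SHecke}

In this section the coefficients are $k$. We write $\langle X\rangle$ for the thick subcategory generated by $X$.

\subsection{Standard and tilting objects}
Let $\cH$ be the category of compact objects in the unipotent free monodromic Hecke category of sheaves on $U\backslash G/U$. It is a $k$-linear stable monoidal $\infty$-category, with convolution $*$ and unit $\one$. The complex $\Lambda:=\RHom(\one,\one)$ is a commutative algebra in degree $0$. We use the following facts, see \cite{BY,BeR,E1,E3}.

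\begin{enumerate}
\item[(H1)] The standard objects $\De_w$, $w\in W$, generate $\cH$, as do the costandard objects $\nabla_w$. We have $\De_1=\nabla_1=\one$ and $\De_w^{-1}\cong\nabla_{w^{-1}}$. If $l(vw)=l(v)+l(w)$, then $\De_v*\De_w\cong\De_{vw}$ and $\nabla_v*\nabla_w\cong\nabla_{vw}$.
\item[(H2)] $\RHom(\De_v,\nabla_w)$ is $\Lambda$ if $v=w$, and $0$ otherwise. The Bruhat stratification gives a finite filtration of the identity functor with subquotients $Z\mapsto\nabla_v\otimes_\Lambda\RHom(\De_v,Z)$.
\item[(H3)] For a simple reflection $s$ there is a morphism $\De_s\to\nabla_s$ with cone in $\langle\one\rangle$.
\item[(H4)] Call an object {\em $\De$-filtered} if it is an iterated extension of objects $\De_w$, without shifts. Define {\em $\nabla$-filtered} likewise, and call an object {\em tilting} if it is both. The indecomposable tilting objects $\Theta_w$ are indexed by $W$ according to their supports, and they generate $\cH$. Convolution with a tilting object, on either side, preserves $\De$-filtered objects and $\nabla$-filtered objects.
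\item[(H5)] The big tilting object $\Xi_J:=\Theta_{w_J}$ has a $\De$-filtration and a $\nabla$-filtration in which each $x\in W_J$ occurs once. It is isomorphic to its left and right duals, and $\De_x*\Xi_J\cong\Xi_J\cong\Xi_J*\De_x$ for $x\in W_J$.
\end{enumerate}

By (H1) and (H5), the object $\Xi_J*\nabla_u$ depends only on $W_Ju$, and it is filtered by the $\nabla_{u'}$ with $u'\in W_Ju$. The same holds on the other side. If $w(J')=J$, then conjugation by $\De_w$ sends $\De_x$ to $\De_{wxw^{-1}}$ and $\nabla_x$ to $\nabla_{wxw^{-1}}$ for $x\in W_{J'}$. Hence
\begin{equation}\label{EConj}
\De_w*\Xi_{J'}\cong\Xi_J*\De_w\qquad\text{if }w(J')=J.
\end{equation}

\subsection{The trace of Frobenius}
The Frobenius induces a monoidal autoequivalence $\mathsf F$ of $\cH$ with $\mathsf F\De_w\cong\De_{\phi(w)}$. By \cite{E1}, restated in \cite[\S1.1]{E3}, the categorical trace of $\mathsf F$ on $\operatorname{Ind}\cH$ is the derived category $D(kG^Fe_G)$. We denote by $\tr$ the universal functor. It satisfies $\tr(X*\mathsf FZ)\cong\tr(Z*X)$, and its values on $\cH$ generate the perfect complexes. We also use the following.

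\begin{enumerate}
\item[(H6)] $\tr\De_w$ is the summand of $R\Gamma_c(Y_{\varnothing,w},k)[l(w)]$ cut out by the principal block of $T^{wF}$. If $\Theta$ is tilting, then $\tr\Theta$ is a projective module in degree $0$. See \cite[\S1.2]{E2}.
\item[(H7)] Let $(J,w)$ be a pair with Levi subgroup $L$, and let $X$ lie in the Hecke category of $L_J$, embedded in $\cH$. Then $\tr(X*\De_w)\cong R_{J,w}(\tr_LX)$. See \cite[\S1.3.1]{E3}.
\end{enumerate}

We recall the reason for (H7). Up to a fixed shift, $\tr X$ is the compactly supported cohomology of the pull-back of $X$ to $G/U$ along $g\mapsto g^{-1}F(g)$. The sheaf $X*\De_w$ is extended by zero from $P_J\dot wF(P_J)$, where it is a shifted pull-back of $X$. By Lang's theorem the preimage of this double coset in $G/U$ is $Y_{J,w}\times_{L^F}L_J/(U\cap L_J)$, and the K\"unneth formula applies.

\begin{Lemma}\label{LGG}
For every pair $(J,w)$ we have $\tr(\Xi_J*\De_w)\cong(k\otimes\cT_{J,w})^{\oplus|W_J|}$.
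\end{Lemma}
\begin{proof}
By (H7) it suffices to treat $J=\Pi$, $w=1$. By (H5) and (H6), $\tr\Xi_\Pi$ is a projective module with character $\sum_y(-1)^{l(y)}\cR_y$. This is $|W|\,[\Gamma_G]$ by (\ref{EChar}), and projective modules are determined by their characters.
\end{proof}

The proof of the next criterion uses the Mackey-type filtration of a trace, cf. \cite{Z}.

\begin{Proposition}\label{PCrit}
Let $X,Y\in\cH$. Suppose that for all $v\in W$ the complex
$$
C_v:=\RHom(X*\De_{\phi(v)},\nabla_v*Y)
$$
has no cohomology in positive degrees. Then $\Hom(\tr X,\tr Y[n])=0$ for $n>0$.
\end{Proposition}
\begin{proof}
By (H1), $\operatorname{Ind}\cH$ is generated by compact invertible objects and has a compact unit, so it is rigid. Morphisms in the trace of a rigid category are given by a homotopy coend:
$$
\RHom(\tr X,\tr Y)\simeq\int^{Z\in\cH}\RHom(X*\mathsf FZ,Z*Y),
$$
cf. \cite{GHW}. Indeed, $\tr$ is a base change of the multiplication functor of $\operatorname{Ind}\cH$. By rigidity, the right adjoint of multiplication is a continuous bimodule functor, and it sends $\one$ to $\int^ZZ\boxtimes Z^\vee$, see \cite[Chapter~1, \S9]{GR}. So the monad of $\tr$ sends $Y$ to $\int^ZZ*Y*(\mathsf FZ)^\vee$, which gives the formula.

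Now apply the filtration of (H2) to the second occurrence of $Z$. The $v$th subquotient is
$$
\int^{Z}\RHom(X*\mathsf FZ,\nabla_v*Y)\otimes_\Lambda\RHom(\De_v,Z)\simeq\Lambda\otimes^{\mathbb L}_{\Lambda\otimes\Lambda}C_v,
$$
by the Yoneda lemma. Since $\Lambda$ lies in degree $0$, this complex has no cohomology in positive degrees.
\end{proof}

Since $kG^F$ is a symmetric algebra, for perfect complexes $P,Q$ we have
\begin{equation}\label{ECY}
\Hom(P,Q[-n])\cong\Hom(Q,P[n])^*.
\end{equation}

\section{Rotation of eigenvectors}\label{SRot}

Throughout the section we fix admissible pairs $(J,w_a)$ and $(K,w_b)$, with vectors $a$ and $b$.

\subsection{Critical times}
Call $t\in[0,\theta]$ {\em critical for $a$} if $e^{it}\beta(a)\in i\R\setminus\{0\}$ for some $\beta\in\Phi$. The times $0$ and $\theta$ are not critical, because $a$ is dominant of type $J$ and $\zeta a=w_a\phi a$. For non-critical $t$, let $x_t$ be the shortest element of $W$ such that $\re(x_t^{-1}e^{it}a)$ is dominant, and set $J_t:=x_t^{-1}(J)$.

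\begin{Lemma}\label{LRot}
\begin{enumerate}
\item[{\rm(i)}] We have $J_t\subseteq\Pi$, and $x_t^{-1}e^{it}a$ is dominant of type $J_t$. Moreover, $x_0=1$, $x_\theta=w_a$ and $J_\theta=\phi(J)$.
\item[{\rm(ii)}] The element $x_t$ is constant between critical times. At a critical time $\tau$ it changes from $x$ to $xs_1\cdots s_n$, where the $s_j=s_{\alpha_j}$ are simple reflections, the lengths add, and
$$
\alpha_j\big((xs_1\cdots s_{j-1})^{-1}e^{i\tau}a\big)\in i\R_{>0}\qquad(1\leq j\leq n).
$$
\end{enumerate}
\end{Lemma}
\begin{proof}
The inversion set $\{\beta>0\mid x_t^{-1}\beta<0\}$ equals $\{\beta>0\mid\re(e^{it}\beta(a))<0\}$. For non-critical $t$, the roots vanishing on $\re(e^{it}a)$ are those in $\Phi_J$, and none of them is an inversion. This gives the first assertion of (i). Next, $w_a^{-1}\zeta a=\phi a$ is dominant and $w_a$ is shortest in $W_Jw_a$, so $x_\theta=w_a$.

If $\beta>0$ is not in $\Phi_J$, then $\re\beta(a)>0$. Since $\theta\leq\pi$, the number $e^{it}\beta(a)$ meets the imaginary axis at most once for $t\in[0,\theta]$, and it does so in $i\R_{>0}$. So the inversion sets increase with $t$, and the new inversions at $\tau$ satisfy $e^{i\tau}\beta(a)\in i\R_{>0}$. These new inversions are the roots $xs_1\cdots s_{j-1}\alpha_j$. This proves (ii).
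\end{proof}

Define $y_t$ and $K_t$ from $b$ in the same way. For small $\epsilon$, the vector $e^{i\epsilon}b$ is again a vector for $(K,w_b)$, and its critical times are those of $b$ shifted by $\epsilon$. So we may and do assume that no time is critical for both $a$ and $b$.

\subsection{Heights}
For $x,y,u\in W$ define the {\em height}
$$
h_{x,y}(u):=\im\langle a,xuy^{-1}b\rangle=\im\langle x^{-1}e^{it}a,\,u\,y^{-1}e^{it}b\rangle,
$$
where $t\in\R$ is arbitrary. For $h\in\R$ set
$$
\cH_{x,y}^{>h}:=\langle\nabla_u\mid h_{x,y}(u)>h\rangle.
$$
If $x^{-1}(J)=J'\subseteq\Pi$, then $h_{x,y}$ is constant on each coset $W_{J'}u$, so $\Xi_{J'}*-$ preserves $\cH^{>h}_{x,y}$. The same holds on the right.

\begin{Lemma}\label{LStep}
Let $x,y\in W$ and $t,h\in\R$, and let $s=s_\alpha$ be a simple reflection. Put $a':=x^{-1}e^{it}a$ and $b':=y^{-1}e^{it}b$.
\begin{enumerate}
\item[{\rm(i)}] Suppose that $\alpha(a')\in i\R_{>0}$ and that $b'$ is dominant of type $K'$. Then $\nabla_s*\cH_{x,y}^{>h}\subseteq\cH^{>h}_{xs,y}$. If $h_{x,y}(u)=h$, then
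$$
\nabla_s*\nabla_u*\Xi_{K'}\cong\nabla_{su}*\Xi_{K'}\quad\text{in}\quad\cH/\cH^{>h}_{xs,y}.
$$
\item[{\rm(ii)}] Suppose that $\alpha(b')\in i\R_{>0}$ and that $a'$ is dominant of type $J'$. Then $\cH_{x,y}^{>h}*\De_s\subseteq\cH^{>h}_{x,ys}$. If $h_{x,y}(u)=h$, then
$$
\Xi_{J'}*\nabla_u*\De_s\cong\Xi_{J'}*\nabla_{us}\quad\text{in}\quad\cH/\cH^{>h}_{x,ys}.
$$
\end{enumerate}
\end{Lemma}
\begin{proof}
With $c:=2/\langle\alpha,\alpha\rangle$ we have $\langle z,sz'\rangle=\langle z,z'\rangle-c\,\alpha(z)\overline{\alpha(z')}$ for $z,z'\in V_\C$.

(i) Write $\alpha(a')=i\lambda$ with $\lambda>0$. Taking $z=a'$ and $z'=ub'$ gives
\begin{equation}\label{ELeft}
h_{xs,y}(su)=h_{x,y}(u),\qquad h_{xs,y}(u)=h_{x,y}(u)-c\lambda\re\,(u^{-1}\alpha)(b').
\end{equation}
If $su>u$, then $\nabla_s*\nabla_u\cong\nabla_{su}$. If $su<u$, then $\De_s*\nabla_u\cong\nabla_{su}$, so by (H3) there is a morphism
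\begin{equation}\label{ECone}
\nabla_{su}\to\nabla_s*\nabla_u\quad\text{with cone in }\langle\nabla_u\rangle.
\end{equation}
In this case $u^{-1}\alpha<0$. So (\ref{ELeft}) gives $h_{xs,y}(u)\geq h_{x,y}(u)$, with strict inequality unless $u^{-1}\alpha\in\Phi_{K'}$. This proves the inclusion.

For the isomorphism, we may replace $u$ by the shortest element of $uW_{K'}$, since this changes neither side, nor the height. If $su>u$ there is nothing to prove. If $su<u$, then $u^{-1}\alpha\notin\Phi_{K'}$, because $u$ preserves the signs of the roots in $\Phi_{K'}$. Hence $h_{xs,y}(u)>h$ and $\nabla_u*\Xi_{K'}\in\cH^{>h}_{xs,y}$. It remains to convolve (\ref{ECone}) with $\Xi_{K'}$.

(ii) Write $\alpha(b')=i\lambda$ with $\lambda>0$. Taking $z=u^{-1}a'$ and $z'=b'$ gives
$$
h_{x,ys}(us)=h_{x,y}(u),\qquad h_{x,ys}(u)=h_{x,y}(u)+c\lambda\re\,(u\alpha)(a').
$$
If $us<u$, then $\nabla_u*\De_s\cong\nabla_{us}$. If $us>u$, then (H3) gives a morphism $\nabla_u*\De_s\to\nabla_{us}$ with cone in $\langle\nabla_u\rangle$. In this case $u\alpha>0$, so $h_{x,ys}(u)\geq h_{x,y}(u)$, with strict inequality unless $u\alpha\in\Phi_{J'}$. This proves the inclusion.

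For the isomorphism, replace $u$ by the longest element of $W_{J'}u$. Then $u^{-1}$ reverses the signs of the roots in $\Phi_{J'}$, so $u\alpha>0$ forces $u\alpha\notin\Phi_{J'}$. We conclude as in (i).
\end{proof}

\begin{Proposition}\label{PRot}
Let $v\in W$ and $h:=\im\langle a,vb\rangle$. If $t\in[0,\theta]$ is critical for neither $a$ nor $b$, and $x=x_t$, $y=y_t$, then
$$
\De_x^{-1}*\Xi_J*\nabla_v*\Xi_K*\De_y\cong\Xi_{J_t}*\nabla_{x^{-1}vy}*\Xi_{K_t}\quad\text{in}\quad\cH/\cH^{>h}_{x,y}.
$$
\end{Proposition}
\begin{proof}
This is clear for $t=0$. Suppose that it holds just before a time $\tau$ which is critical for $a$, and write $J',K'$ for the values of $J_t,K_t$ there. Put $u:=x^{-1}vy$, so that $h_{x,y}(u)=h$. At $\tau$, the element $x$ changes to $xz$ with $z=s_1\cdots s_n$ as in Lemma~\ref{LRot}(ii), and $J'$ changes to $J'':=z^{-1}(J')$. The element $y$ does not change, and $y^{-1}e^{i\tau}b$ is dominant of type $K'$.

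Apply Lemma~\ref{LStep}(i) at time $\tau$ to $s_1,\dots,s_n$ in turn. We find that convolution with $\De_z^{-1}=\nabla_{s_n}*\dots*\nabla_{s_1}$ maps $\cH^{>h}_{x,y}$ into $\cH^{>h}_{xz,y}$, and that
$$
\De_z^{-1}*\nabla_u*\Xi_{K'}\cong\nabla_{z^{-1}u}*\Xi_{K'}\quad\text{in}\quad\cH/\cH^{>h}_{xz,y}.
$$
Now convolve on the left with $\Xi_{J''}$, which preserves $\cH^{>h}_{xz,y}$. By (\ref{EConj}) we have $\Xi_{J''}*\De_z^{-1}\cong\De_z^{-1}*\Xi_{J'}$, so the claim holds just after $\tau$. A time critical for $b$ is treated in the same way, using Lemma~\ref{LStep}(ii).
\end{proof}

\subsection{Vanishing of extensions}

\begin{Theorem}\label{TVan}
For all $\ell\nmid q$ and all $d$, the complex $\RHom(\cT(G),\cT(G))$ is a free $\cO$-module in degree $0$.
\end{Theorem}
\begin{proof}
Put $X:=\Xi_J*\De_{w_a}$ and $Y:=\Xi_K*\De_{w_b}$. Since $\Xi_J$ is self-dual, the complex $C_v$ of Proposition~\ref{PCrit} is
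$$
C_v=\RHom(\De_{\phi(v)},\ \De_{w_a}^{-1}*\Xi_J*\nabla_v*\Xi_K*\De_{w_b}).
$$
Let $h:=\im\langle a,vb\rangle$. Since $w_a^{-1}\zeta a=\phi a$ and $w_b^{-1}\zeta b=\phi b$, we have
$$
h_{w_a,w_b}(\phi(v))=\im\langle\phi a,\phi vb\rangle=h.
$$
So by (H2), the functor $\RHom(\De_{\phi(v)},-)$ vanishes on $\cH^{>h}_{w_a,w_b}$. Proposition~\ref{PRot} for $t=\theta$ now yields
$$
C_v\simeq\RHom(\De_{\phi(v)},\ \Xi_{\phi(J)}*\nabla_{w_a^{-1}vw_b}*\Xi_{\phi(K)}).
$$
The second argument is $\nabla$-filtered by (H4), so $C_v$ lies in degree $0$.

By Proposition~\ref{PCrit} and Lemma~\ref{LGG}, we get $\Hom(k\otimes\cT_{J,w_a},k\otimes\cT_{K,w_b}[n])=0$ for $n>0$. Exchanging the two pairs and using (\ref{ECY}), we get the same for $n<0$. Thus the perfect complex of $\cO$-modules $\RHom(\cT(G),\cT(G))$ has its reduction to $k$ concentrated in degree $0$, and the theorem follows.
\end{proof}

\section{Generation}\label{SGen}

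Throughout the section we assume (\ref{EA}). This assumption is inherited by $d$-split Levi subgroups.

\subsection{The Steinberg block}
We use two results on unipotent blocks.
\begin{enumerate}
\item[(B1)] The unipotent characters form a basic set for $\cO G^Fe_G$ \cite{GH}.
\item[(B2)] Two unipotent characters lie in the same block if and only if they lie in the same $d$-Harish-Chandra series \cite{CE}. Lusztig induction from $d$-split Levi subgroups respects these series, and the series of a $d$-cuspidal pair is in bijection with the irreducible characters of its relative Weyl group \cite[Theorem 3.2]{BMM}.
\end{enumerate}
Recall also that Lusztig restriction sends $\St_G$ to $\pm\St_L$ \cite{DM1}. In particular, $\St_G$ lies in the series of $(L_0,\St_{L_0})$.

\begin{Lemma}\label{LBlock}
The block $\cB(G)$ has $|\Irr W_d|$ simple modules, and $\cT(G)$ is a complex of $\cB(G)$-modules.
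\end{Lemma}
\begin{proof}
The first claim follows from (B1) and (B2). Let $P$ be the component of $\cT_{J,w}$ outside $\cB(G)$. The unipotent part of $[\cT_{J,w}]$ is $\pm R_L^G(\St_L)$, which lies in $\cB(G)$ by (B2). So $[P]$ is a virtual projective character of $\cO G^Fe_G$ with zero unipotent part, and it vanishes by (B1). By Theorem~\ref{TVan}, $\End(P)$ is free of rank $\langle[P],[P]\rangle=0$, whence $P=0$.
\end{proof}

\subsection{Groups of linear type}
Let $\Psi$ be a $\phi$-orbit of $r$ irreducible components of $\Phi$, of type $A_{m-1}$, and let $V_1$ be the span of one of these components. We call $\Psi$ {\em linear} if some element of $W\phi^r$ acts on $V_1$ as the scalar $\zeta^r$. Equivalently, the corresponding factor of $G^F$ has the type of $GL_m(\varepsilon q^r)$ with $\varepsilon=\pm1$ and $\varepsilon q^r\equiv1\pmod\ell$. Here $GL_m(-Q)$ means $GU_m(Q)$.

We say that $G$ is {\em of linear type} if $\Phi=\Psi_0\sqcup\Psi_1\sqcup\dots\sqcup\Psi_n$, where $\Psi_1,\dots,\Psi_n$ are linear orbits, and $\Psi_0$ is a union of components on whose span no element of $W\phi$ has the eigenvalue $\zeta$. In this case $W_d\cong\mathfrak S_{m_1}\times\dots\times\mathfrak S_{m_n}$.

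\begin{Proposition}\label{PLin}
If $G$ is of linear type, then $k\otimes\cT(G)$ generates the perfect complexes over $k\otimes\cB(G)$.
\end{Proposition}
\begin{proof}
{\em Step 1.} Let $I\subseteq\Pi$ be a union of components of the Dynkin diagram. We claim that
$$
\mathcal P:=\bigoplus_{x\in W}\tr(\Theta_x*\De_{w_I})
$$
is a tilting complex for $kG^Fe_G$. It generates, because the $\Theta_x*\De_{w_I}$ generate $\cH$. Conjugation by $\De_{w_I}$ permutes the standard objects. So for $X=\Theta_x*\De_{w_I}$ and $Y=\Theta_{x'}*\De_{w_I}$, the complex $C_v$ has the form $\RHom(\Theta_x*\De_{v'},\nabla_v*\Theta_{x'})$. This lies in degree $0$ by (H4) and (H2). The claim follows from Proposition~\ref{PCrit} and (\ref{ECY}).

{\em Step 2.} We construct some admissible pairs. Consider one linear orbit, with $r,m,V_1$ as above. Choose $w_1$ in the Weyl group of the component spanning $V_1$ such that $w_1\phi^r$ acts on $V_1$ as $\zeta^r$. Fix $\eta\in\C$ with $\re(\eta\zeta^j)\neq0$ for all integers $j$. For a dominant vector $p\in V_1$, the vector
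$$
\eta\sum_{j=0}^{r-1}\zeta^{-j}\phi^jp
$$
is a $\zeta$-eigenvector of $w_1\phi$. Apply to it the longest elements of those components in which $\re(\eta\zeta^{-j})<0$. We obtain a $\zeta$-eigenvector whose $j$th component is $\eta_j$ times a real dominant vector. Here $\re\eta_j>0$, and $\eta_j=\pm\eta\zeta^{-j}$ does not depend on $p$.

Add such vectors over all the linear orbits. For each tuple $\mu=(\mu^1,\dots,\mu^n)$ of partitions of $m_1,\dots,m_n$, choose the vectors $p$ with stabilizers the Young subgroups $\mathfrak S_{\mu^1},\dots,\mathfrak S_{\mu^n}$. This gives a vector $a_\mu$ for an admissible pair $(J_\mu,w_\mu)$.

Let $I$ be the union of the components with $\re(\zeta\eta_j)<0$. It does not depend on $\mu$. Both $w_I^{-1}$ and $w_\mu^{-1}$ make $\re(\zeta a_\mu)$ dominant, so $w_I\in W_{J_\mu}w_\mu$. By (H5),
$$
\Xi_{J_\mu}*\De_{w_\mu}\cong\Xi_{J_\mu}*\De_{w_I}.
$$
By Lemma~\ref{LGG}, each $k\otimes\cT_{J_\mu,w_\mu}$ therefore lies in $\add\mathcal P$.

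{\em Step 3.} For $y\phi\in W\phi$ and a linear orbit, $\zeta^{-r}(y\phi)^r$ acts on $V_1$ as an element of $\mathfrak S_m$. This attaches to $y\phi$ a tuple of cycle types, which depends only on its $W$-conjugacy class. The tuples occurring in $W_{J_\mu}w_\mu\phi$ are exactly the refinements of $\mu$. The sign $(-1)^{l(y)}$ is constant on classes. So by (\ref{EOrth}) and (\ref{EChar}), the characters $[\cT_{J_\mu,w_\mu}]$ are linearly independent. There are $|\Irr W_d|$ of them.

By Lemma~\ref{LBlock}, the $\cB(G)$-component of $\mathcal P$ has exactly $|\Irr W_d|$ indecomposable summands up to isomorphism. By linear independence, each of them must occur in some $k\otimes\cT_{J_\mu,w_\mu}$. As they generate, so does $k\otimes\cT(G)$.
\end{proof}

\subsection{Reduction to linear type}

\begin{Lemma}\label{LLevi}
There is a $d$-split Levi subgroup $L$ of linear type with $\ell\nmid[G^F:L^F]$.
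\end{Lemma}
\begin{proof}
The statement depends only on $(\Phi,\phi)$, and the $\phi$-orbits of components can be treated separately. For an orbit of $r$ components, the $\zeta$-eigenvectors of $y\phi$ correspond to the $\zeta^r$-eigenvectors of $(y\phi)^r$ on one component. Replacing $q$ by $q^r$, we may assume that $\Phi$ is irreducible. We use the order formulas, and the fact that $\ell\mid\Phi_j(q)$ if and only if $j=d\ell^i$ for some $i\geq0$. The $d$-split Levi subgroups of classical groups are listed in \cite[\S3]{BMM}.

For type $GL_n(\varepsilon q)$, let $r$ be the order of $\varepsilon q$ modulo $\ell$, and write $n=rm+n_0$ with $0\leq n_0<r$. Take $L^F$ of type $GL_m((\varepsilon q)^r)\times GL_{n_0}(\varepsilon q)$.

For types $B_n$, $C_n$, $D_n$ and ${}^2D_n$, let $r$ be the order of $q^2$ modulo $\ell$, and choose $\varepsilon=\pm1$ with $\varepsilon q^r\equiv1\pmod\ell$. Take $L^F$ of type $GL_m(\varepsilon q^r)\times G_{n_0}$, where $G_{n_0}$ is a classical group of the same series and $n=rm+n_0$ with $0\leq n_0<r$. There is one exception. For $SO^\delta_{2n}$ with $r\mid n$ and $\delta\neq\varepsilon^{n/r}$, take $m=n/r-1$ and $G_{n_0}=SO_{2r}^{-\varepsilon}$.

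In all these classical cases the second factor has order prime to $\ell$, and the first factor has the full $\ell$-part of the order of the group.

For the exceptional types, including ${}^3D_4$, we have $\ell\geq5$, and $\ell\geq7$ in type $E_8$. If no $\Phi_{d\ell^i}$ with $i\geq1$ divides the order polynomial, take $L=L_0$. The remaining cases are:
\begin{itemize}
\item $\ell=5$, with $(E_6,d=1)$, $({}^2E_6,d=2)$ or $(E_7,d\leq2)$;
\item $\ell=7$, with $(E_7,d\leq2)$ or $(E_8,d\leq2)$.
\end{itemize}
In each of them $\zeta=\pm1$ belongs to $W\phi$, and the only extra factor is $\Phi_{d\ell}$, to the first power. Take the Levi subgroup with coset $\zeta W_J$, where $J$ has type $A_{\ell-1}$. Its order polynomial contains $\Phi_{d\ell}$ and the full power of $\Phi_d$.
\end{proof}

The next lemma is an application of Brou\'e's form of Higman's criterion \cite{Br2}.

\begin{Lemma}\label{LHigman}
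Let $(J,w)$ be a pair whose Levi subgroup $L$ satisfies $\ell\nmid[G^F:L^F]$. Then every perfect complex over $k\otimes\cB(G)$ is a direct summand of $R_{J,w}(Q)$ for some perfect complex $Q$ over $k\otimes\cB(L)$.
\end{Lemma}
\begin{proof}
Let $M$ be the $(\cB(G),\cB(L))$-component of a complex of bimodules, projective on both sides, representing $R_{J,w}$. Let $M^\vee$ be its $\cO$-dual. The unit of one adjunction and the counit of the other give morphisms of complexes of bimodules
$$
\cB(G)\to M\otimes_{\cB(L)}M^\vee\to\cB(G).
$$
Their composite is multiplication by a central element $z$.

For a single bimodule, $z$ acts on an irreducible character $\chi$ by the scalar $[G^F:L^F]\,\psi(1)/\chi(1)$, where $\psi$ is the character of $M^\vee\otimes\chi$, see \cite{Br2}. For a complex the counit is a supertrace, so the same formula holds up to a global sign, with $\psi$ now a virtual character.

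For $\chi=\St_G$ we have $\psi=\pm\St_L$. So the scalar is $\pm[G^F:L^F]$ times a power of $q$, which is a unit. Since the centre of $\cB(G)$ is local, $z$ is invertible. Hence any $P$ is a direct summand of $M\otimes(M^\vee\otimes P)$, and we take $Q=M^\vee\otimes P$.
\end{proof}

\begin{Theorem}\label{TTilt}
The complex $\cT(G)$ is a tilting complex for $\cB(G)$. If $(J,w)$ is an admissible pair whose Levi subgroup $L$ is as in Lemma~\ref{LLevi}, then already $R_{J,w}\cT(L)$ is a tilting complex for $\cB(G)$.
\end{Theorem}
\begin{proof}
By Lemma~\ref{LTrans}, $R_{J,w}\cT(L)$ is a summand of $\cT(G)$. By Theorem~\ref{TVan} and Lemma~\ref{LBlock}, both are perfect complexes over $\cB(G)$ whose reductions to $k$ have no self-extensions in non-zero degrees. By Proposition~\ref{PLin} for $L$ and Lemma~\ref{LHigman}, the reduction of $R_{J,w}\cT(L)$ generates. So both reductions are tilting complexes, and hence so are the complexes themselves \cite{Ri2}.
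\end{proof}

By Rickard's theorem \cite{Ri1}, we now have $D^b(\cB(G))\simeq D^b(\cS_d(G))$. Together with \cite{CRi}, this completes the proof of Theorem~\ref{T1}.

\begin{Corollary}\label{CInd}
For an admissible pair $(J,w)$, the isomorphism class of $\cT_{J,w}$ depends only on the $G^F$-conjugacy class of its Levi subgroup.
\end{Corollary}
\begin{proof}
By (\ref{EChar}), this is true for the character of $\cT_{J,w}$. The indecomposable summands of a tilting complex have linearly independent characters.
\end{proof}

\section{The algebras $\cS_d(G)$}\label{SAlg}

\subsection{Ranks}
Let $E\subseteq V_\C$ be maximal among the $\zeta$-eigenspaces of the elements of $W\phi$. By \cite{S,BM}, all such subspaces are $W$-conjugate, and $W_d\cong N_W(E)/C_W(E)$. The $d$-split Levi subgroups $L\supseteq L_0$ correspond to the stabilizers in $W$ of vectors $a\in E$, and $W_d(L)$ is then the stabilizer of $a$ in $W_d$.

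The Gelfand--Graev character is multiplicity free, with one constituent for each semisimple class of the dual group \cite[10.7]{DL}. Combining this with (\ref{EOrth}) and (\ref{EChar}), for a Levi subgroup $H$ with coset $W_Hy\phi$ we get
\begin{equation}\label{EGamma}
\gamma(H)=\langle[\Gamma_H],[\Gamma_H]\rangle=\frac1{|W_H|}\sum_{y'\in W_Hy}|T^{y'F}|_\ell.
\end{equation}

\begin{Theorem}\label{TRank}
For $d$-split Levi subgroups $L,M\supseteq L_0$ we have
$$
\rk\Hom(\cT_L,\cT_M)=\sum_{x\in W_d(L)\backslash W_d/W_d(M)}\gamma(L\cap{}^xM).
$$
Under {\rm(\ref{EA})}, the algebra $\cS_d(G)$ has $|\Irr W_d|$ simple modules.
\end{Theorem}
\begin{proof}
The last statement follows from Theorem~\ref{TTilt} and Lemma~\ref{LBlock}.

By Theorem~\ref{TVan}, the rank equals $\langle[\cT_L],[\cT_M]\rangle$. Let $a,b\in E$ correspond to $L,M$, with stabilizers $W_a,W_b$. By (\ref{EOrth}) and (\ref{EChar}), the inner product is
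$$
\frac1{|W_a||W_b|}\sum_{v\in W}\ \sum_{y}|T^{yF}|_\ell,
$$
where $y$ runs over the elements of $W$ such that $a$ and $vb$ are both $\zeta$-eigenvectors of $y\phi$. If there is such a $y$, these elements form a coset of $W_a\cap vW_bv^{-1}$, which defines a $d$-split Levi subgroup $H$. By (\ref{EGamma}), the double coset $W_avW_b$ then contributes $\gamma(H)$. So the rank is the sum of $\gamma(H)$ over the $W$-orbits of pairs in $Wa\times Wb$ which lie in a common $\zeta$-eigenspace. Every such orbit meets $E\times E$.

Suppose that $g\in W$ maps one pair in $E\times E$ to another, and let $W_Hy\phi$ be the coset defined by the second pair. Then $E$ and $gE$ are both maximal $\zeta$-eigenspaces for this coset, so they are $W_H$-conjugate. Hence $g$ may be chosen in $N_W(E)$. The same argument for single vectors gives $Wa\cap E=W_da$ and $Wb\cap E=W_db$. So our orbits are the $W_d$-orbits on $W_da\times W_db$, that is, the double cosets in the statement. The pair $(a,xb)$ has Levi subgroup $L\cap{}^xM$.
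\end{proof}

\subsection{Exactness}
Assume (\ref{EA}). The standard $t$-structure of $\cS_d(G)$ corresponds to a $t$-structure on $D^b(\cB(G))$. An object $X$ lies in degrees $\leq0$ (resp. $\geq0$) if and only if $\Hom(\cT(G),X[n])=0$ for $n>0$ (resp. $n<0$).

\begin{Theorem}\label{TExact}
Let $(J,w)$ be admissible, with Levi subgroup $L$. Then the components of $R_{J,w}$ and ${}^*R_{J,w}$ between $D^b(\cB(L))$ and $D^b(\cB(G))$ are exact for these $t$-structures.
\end{Theorem}
\begin{proof}
Denote the two components by $R$ and ${}^*R$. They are adjoint to each other on both sides. By Lemma~\ref{LTrans} we have $R\cT(L)\in\add\cT(G)$, so ${}^*R$ is exact by adjunction.

By adjunction and Theorem~\ref{TVan}, there are no morphisms of non-zero degree between the perfect complex ${}^*R\cT(G)$ and the tilting complex $\cT(L)$, in either direction. Hence ${}^*R\cT(G)\in\add\cT(L)$, and so $R$ is exact.
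\end{proof}

\subsection{General linear groups}\label{SSGL}
We keep the assumption (\ref{EA}) and take $G^F=GL_{dm}(q)$. Here $\cB(G)$ is the principal block, $W_d=C_d\wr\mathfrak S_m$, and Lemma~\ref{LLevi} gives $L^F=GL_m(q^d)$. For a composition $\lambda$ of $m$ with $m$ non-negative parts, let $L_\lambda$ be the Levi subgroup with $L_\lambda^F=\prod_jGL_{\lambda_j}(q^d)$. By Theorem~\ref{TTilt} and Corollary~\ref{CInd}, the complex $\bigoplus_\lambda\cT_{L_\lambda}$ is tilting. Denote its endomorphism algebra by $\cS$. For $d>1$, it follows from \cite{CR} that every unipotent block of weight $m$ of any $GL_n(q)$ is derived equivalent to $\cS$.

The double cosets $\mathfrak S_\lambda\backslash W_d/\mathfrak S_\mu$ are indexed by the arrays $(c_{j,j'}^g)$ of non-negative integers, with $1\leq j,j'\leq m$ and $g\in C_d$, which have row sums $\lambda$ and column sums $\mu$. The corresponding intersection is $\prod GL_{c^g_{j,j'}}(q^d)$. Put $\ell^\nu:=(q^d-1)_\ell$. Counting the Frobenius orbits on roots of unity of $\ell$-power order, we deduce from Theorem~\ref{TRank} that $\rk\cS$ is the coefficient of $t^m$ in
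$$
(1-t)^{-d\ell^\nu m^2}\prod_{j\geq1}(1-t^{\ell^j})^{-d\ell^{\nu-1}(\ell-1)m^2}.
$$
The coefficient of $t^m$ in the first factor is the rank of the generalized Schur algebra $S^A(m,m)$ of \cite{KM}, where $A=\cO[C_{\ell^\nu}\rtimes C_d]$ is the local model for weight one. So $\cS$ has the rank of the schurification of $A$ exactly when $m<\ell$, that is, when the defect groups are abelian. The remaining factors come from the $\ell$-elements outside the Sylow $\Phi_d$-torus, and have no counterpart for symmetric groups.

Theorem~\ref{TRank} suggests that the multiplication in $\cS_d(G)$ is local as well.

\begin{Question}
Under (\ref{EA}), does the Morita equivalence class of $\cS_d(G)$ depend only on the $\ell$-fusion system of $G^F$?
\end{Question}

\end{document}
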